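\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\tB{\widetilde{\mathcal{B}}}
\newcommand\tpi{\widetilde{\pi}}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\del{\partial}
\newcommand\id{\mathrm{id}}
\newcommand\diam{\operatorname{diam}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title[Polynomial basins and the connectedness locus]{The topology of the space of polynomial basins and of the connectedness locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

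\begin{abstract}
We determine the topology of the moduli space of polynomial basins of infinity. In every degree it is homeomorphic to the moduli space of polynomials, and the map restricting a polynomial to its basin is a limit of homeomorphisms. The main step is to show that the parameter pieces of Branner and Hubbard are cells in all degrees, so that every fiber of the restriction map is cell-like. For the fiber containing $z^d$, we also extend Yoccoz's theorem on the Mandelbrot set to all degrees: the connectedness locus is locally connected at every finitely renormalizable polynomial whose cycles are all repelling.
\end{abstract}


\maketitle

\section{Introduction}

This article is about the way the moduli space $\cM_d$ of complex polynomials of degree $d\geq 2$ is organized by the dynamics on the basins of infinity
$$X(f)=\{z\in\C: f^n(z)\to\infty\}.$$
DeMarco and Pilgrim introduced the space $\cB_d$ of conformal conjugacy classes of restrictions $(f,X(f))$. They showed that the restriction map $\pi:\cM_d\to\cB_d$ has connected fibers \cite{DP:basins}, and they classified the topological conjugacy classes in $\cB_d$ \cite{DP:class}. Our goal is to find the topological type of $\cB_d$ itself and to understand the sets that $\pi$ collapses.

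It is convenient to work also with the space $\cP_d\simeq\C^{d-1}$ of monic centered polynomials. We write $\tpi:\cP_d\to\tB_d$ for the quotient map that identifies two polynomials when their basins are conformally conjugate by a map tangent to the identity at infinity. The restriction map crushes the connectedness locus $\cC_d$ to a point, and already in degree 3 it crushes uncountably many copies of the Mandelbrot set. Our first result says that the topological type survives all of this.

\begin{theorem}\label{main1}
For every $d\geq2$, the space $\cB_d$ is homeomorphic to $\cM_d$, and $\tB_d$ is homeomorphic to $\C^{d-1}$. More precisely, over any open subset of $\cB_d$ or $\tB_d$, the restriction map is a limit of homeomorphisms, uniformly on compact sets.
\end{theorem}

The proof rests on a description of the fibers. Let $G_f$ be the escape rate, and put $X_t(f)=\{G_f>t\}$. We call $t>0$ {\em regular} for $f$ if it is a regular value of $G_f$. The {\em parameter piece} $Y_t(f)$ is then the set of $g\in\cP_d$ for which $t$ is regular and $g|X_t(g)$ is conformally conjugate to $f|X_t(f)$, by a map tangent to the identity at infinity.

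\begin{theorem}\label{main2}
Every parameter piece $Y_t(f)$ is a complex submanifold of $\cP_d$ homeomorphic to $\C^m$, where $m$ is the number of critical points with escape rate less than $t$. Every fiber of $\tpi$ is cellular, and every fiber of $\pi$ is cell-like.
\end{theorem}

\noindent
Critical points are counted with multiplicity. A compact set in a manifold is {\em cellular} if it is the intersection of a sequence of closed cells of full dimension, each in the interior of the one before. A compact set is {\em cell-like} if it can be contracted to a point in each of its neighborhoods.

Our last result concerns the local topology of the fiber $\cC_d$. A space is {\em locally connected at a point} if that point has arbitrarily small connected neighborhoods, not necessarily open.

\begin{theorem}\label{main3}
For every $d\geq2$, the connectedness locus $\cC_d$ is locally connected at each of its points that is at most finitely renormalizable and has only repelling cycles in $\C$.
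\end{theorem}

\noindent
The theorem applies to every polynomial whose critical points are all strictly preperiodic. By results of Dujardin and Favre \cite{DF}, it also applies almost everywhere with respect to the bifurcation measure. It makes no assertion about polynomials that have a non-repelling cycle or are infinitely renormalizable.

\bigskip\noindent{\bf Motivation and context.}
The connectedness locus is known to be cell-like by work of Douady and Hubbard in degree 2 \cite{DH1}, Branner and Hubbard in degree 3 \cite{BH1}, and Lavaurs in general \cite{La}. In degree 3, every other fiber of $\pi$ is a point or a homeomorphic copy of the Mandelbrot set \cite{BH2}. In all degrees, the fiber through a polynomial with Cantor Julia set is a point \cite{Zh,YZ}. For the remaining fibers, the general result available was the connectedness theorem of \cite{DP:basins}. As DeMarco and Pilgrim point out there, one cannot simply read off their topology from connectedness loci of lower degree, because straightening is discontinuous \cite{DH2,In}. The stretching deformation of Branner and Hubbard suffers from the same defect. We get around it by replacing the stretching of a parameter piece with a smooth isotopy. Neither the theorem of Lavaurs nor the connectedness theorem is used in proving Theorem \ref{main2}, which contains both.

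Theorem \ref{main2} also carries the classification of \cite{DP:class} back to polynomials. By the Vietoris--Begle theorem, every compact subset of $\cB_d$ has the same \v{C}ech cohomology as its preimage in $\cM_d$. This applies to the bundles over tori formed by the basins with a given pictograph and given critical escape rates.

For $d=2$, Theorem \ref{main3} is Yoccoz's theorem \cite{Hu}. It was extended to the families $z^d+c$ by Avila, Kahn, Lyubich and Shen \cite{AKLS}. These proofs have two parts: a rigidity theorem, and a deduction of local connectivity from rigidity. Kozlovski and van Strien proved rigidity for any number of critical points \cite{KvS}, and we rely on their theorem. The classical deduction, however, uses the planarity of the parameter space, where parameter rays cut the connectedness locus at finitely many points. There is no such cutting in higher dimension, and $\cC_3$ in fact fails to be locally connected at some points \cite{La}. Our contribution is a replacement for this second part. It uses a form of Kiwi's combinatorial continuity \cite{Ki} that holds on all of $\cP_d$, and not only near the shift locus. We know of no earlier proof of Theorem \ref{main3} for any $d\geq3$.

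\bigskip\noindent{\bf Structure of the article.}
There are three parts.

\medskip\noindent{\bf Part I. Local structure.}
Section \ref{sec:basins} collects the deformations that we need. In Section \ref{sec:families} we show that parameter pieces are manifolds and form fiber bundles as the basin varies.

\medskip\noindent{\bf Part II. The space of basins.}
In Section \ref{sec:cells} we stretch a parameter piece until a large part of it can be identified with a domain in a product of spaces of polynomials. In Section \ref{sec:shrinking} we use the resulting contractions to shrink all fibers of $\pi$ at once, proving Theorems \ref{main1} and \ref{main2}.

\medskip\noindent{\bf Part III. The connectedness locus.}
In Section \ref{sec:nbhds} we construct neighborhoods of a polynomial that are invariant under stretching. Theorem \ref{main3} is deduced in Section \ref{sec:lc}. This part depends only on Section \ref{sec:basins}.

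\bigskip\bigskip
\begin{center}\textsc{{\bf I. Local structure}}\end{center}

\section{Basins and their deformations}\label{sec:basins}

In this section we fix notation and review two kinds of quasiconformal deformation.

\subsection{Heights}
The function $G_f(z)=\lim d^{-n}\log^+|f^n(z)|$ is continuous in $(f,z)$ and pluriharmonic where it is positive. We call it the {\em height} of $z$. The largest height of a critical point is denoted $M(f)$. It is a continuous proper function on $\cP_d$ with zero set $\cC_d$ \cite{BH1}. Each $X_t(f)$ is connected. Above height $M(f)$ there is a B\"ottcher coordinate of the form $z+O(1/z)$, which depends holomorphically on $f$.

The flat metric $2|\del G_f|$ on $X(f)$ gives each level set total length $2\pi$. Its singularities are the escaping critical points and their iterated preimages. Thus $t$ is regular exactly when no $d^nt$ with $n\geq0$ is a critical height.

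The group $\Gamma$ of $(d-1)$st roots of unity acts linearly on $\cP_d$ by conjugation, with quotient $\cM_d$.

\subsection{Restricted basins}\label{restricted}
For $t\geq0$, write $f\sim_tg$ if there is a conformal conjugacy $\phi:X_t(f)\to X_t(g)$ tangent to the identity at infinity. Such a conjugacy matches the B\"ottcher coordinates, so it is unique and preserves heights.

\begin{lemma}\label{relation}
\begin{enumerate}
\item The set of triples $(f,g,t)$ with $f\sim_tg$ is closed, and the conjugacy varies continuously with the triple.
\item We have $f\sim_0g$ if and only if $f\sim_tg$ for all $t>0$.
\item If $f\sim_tg$ and all values in $[t',t]$ are regular for both maps, then $f\sim_{t'}g$.
\end{enumerate}
\end{lemma}

\proof
Along a convergent sequence of triples the conjugacies are locally bounded, because they preserve heights. Any limit preserves heights and matches the B\"ottcher coordinates. It is therefore a proper holomorphic map of degree one, which proves (1). Statement (2) follows from uniqueness. In (3), the regions between heights $t'$ and $t$ are unions of flat cylinders, and $\phi$ extends across them as an isometry.
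\qed

\medskip
If $f\sim_tg$, then $\max(M(f),t)=\max(M(g),t)$. So the classes of $\sim_t$ are compact, the quotient $\tB_d=\cP_d/\!\sim_0$ is locally compact and metrizable, and $\tpi$ is proper. We have $\cB_d=\tB_d/\Gamma$; the quotient topology agrees with the Gromov--Hausdorff topology by \cite[Lemma 3.3]{DP:basins}. Parts (1) and (2) of the lemma show that, for $f$ in a fixed compact set,
\begin{equation}\label{small}
\sup\{\dist(\tpi f,\tpi g): f\sim_tg\}\longrightarrow0\quad\text{as }t\to0.
\end{equation}

Suppose $t$ is regular for $f$. Then $Y_t(f)$ consists of those $g\sim_tf$ that have no critical point of height $t$. We call a critical point of such a $g$ {\em high} or {\em low} according as its height is greater or less than $t$. Let $\ell(g)$ be the largest height of a low critical point, or $0$ if there is none. For $t'<t$, the set $\{g\in Y_t(f):\ell(g)\leq t'\}$ is compact.

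\subsection{Moving a critical value}
The following surgery is standard.

\begin{lemma}\label{surgery}
Let $g\in\cP_d$, and let $\Delta$ be a finite union of disjoint closed disks in $\{\tau/d<G_g<\tau\}$. Let $F_\lambda:\C\to\C$ be a smooth family of maps, holomorphic in the parameter $\lambda$, with $F_0=g$. Suppose that $F_\lambda=g$ outside $\Delta$ and that $F_\lambda$ is holomorphic on a fixed neighborhood of the critical points of $g$.

Then for small $\lambda$ there are quasiconformal maps $\psi_\lambda(z)=z+O(1/z)$, holomorphic in $\lambda$ and with $\psi_0=\id$, such that $g_\lambda=\psi_\lambda F_\lambda\psi_\lambda^{-1}$ is a holomorphic family in $\cP_d$. The map $\psi_\lambda$ is conformal near the critical points of $g$ in $\Delta$, and it restricts to a conformal conjugacy $X_\tau(g)\to X_\tau(g_\lambda)$.
\end{lemma}

\proof
For small $\lambda$, the map $F_\lambda$ is quasiregular and sends $\Delta$ into $\{\tau<G_g<d\tau\}$. Take its Beltrami coefficient on $\Delta$, pull it back to the pairwise disjoint sets $g^{-n}(\Delta)$, and extend by zero. The result is $F_\lambda$-invariant and holomorphic in $\lambda$. Let $\psi_\lambda$ be the normalized solution given by the Ahlfors--Bers theorem. The coefficients of $g_\lambda$ are polynomials in the Laurent coefficients of $\psi_\lambda$, so they are holomorphic in $\lambda$. Finally, the escape rate of $F_\lambda$ equals $G_g$ on $X_\tau(g)$ and is at most $\tau$ elsewhere.
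\qed

\medskip
Critical heights can be differentiated even where critical points collide.

\begin{lemma}\label{derivative}
Let $g_u$ be a smooth path in $\cP_d$, and let $c(u)$ be a continuous choice of escaping critical point. Then $G_{g_u}(c(u))$ is differentiable in $u$, and its derivative is the value of $\del_uG_{g_u}(z)$ at $z=c(u)$.
\end{lemma}

\proof
We work at $u=0$. Since $\del_zG_{g_u}$ vanishes at $c(u)$, we have $\del_zG_{g_0}(c(u))=O(u)$. The holomorphic function $\del_zG_{g_0}$ has an isolated zero at $c(0)$, so
$$G_{g_0}(c(u))-G_{g_0}(c(0))=O\big(|c(u)-c(0)|\;|\del_zG_{g_0}(c(u))|\big)=o(u).$$
The remaining difference $G_{g_u}(c(u))-G_{g_0}(c(u))$ gives the stated derivative.
\qed

\subsection{Stretching}\label{stretching}
For $f\in\cP_d$ and $s>0$, there is a unique $S_sf\in\cP_d$ conjugate to $f$ by a quasiconformal map that has zero Beltrami coefficient on the filled Julia set and equals $w\mapsto w|w|^{s-1}$ in the B\"ottcher coordinates \cite{BH1}. This conjugacy multiplies heights by $s$, preserves external rays, and has dilatation $\max(s,1/s)$. The path $s\mapsto S_sf$ is real analytic, and $S_sS_{s'}=S_{ss'}$. Stretching commutes with $\Gamma$, and $f\sim_tg$ implies $S_sf\sim_{st}S_sg$.

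We do not assume that $S_s$ is continuous. Say that $g$ is an {\em inner deformation} of $f$ if the two are conjugate by a quasiconformal map that is conformal on $X(f)$ and tangent to the identity at infinity. Scaling the Beltrami coefficient of this map joins $f$ to $g$ by a path of inner deformations. The next lemma uses a compactness argument of Douady and Hubbard \cite{DH2}. Shen and Wang use that argument in a similar way for straightening maps \cite{SW}.

\begin{lemma}\label{connected}
If $E\subset\cP_d$ is connected and invariant under inner deformation, then $S_sE$ is connected.
\end{lemma}

\proof
A quasiconformal conjugacy that is conformal near infinity is conformal on the whole basin. It follows that $S_sE$ is also invariant under inner deformation. Let $A$ be relatively open and closed in $S_sE$. It suffices to show that $S_s^{-1}A$ is closed in $E$, since the same will hold for its complement.

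Let $g_n\in S_s^{-1}A$ converge to $g\in E$. After passing to a subsequence, $S_sg_n$ converges to some $h\in\cP_d$, and the stretching conjugacies converge to a quasiconformal conjugacy from $g$ to $h$. The limit equals $w|w|^{s-1}$ in the B\"ottcher coordinates, so $h$ is an inner deformation of $S_sg$. Hence $h\in S_sE$, and so $h\in A$. A path in $S_sE$ joins $h$ to $S_sg$, and therefore $S_sg\in A$.
\qed

\section{Parameter pieces in families}\label{sec:families}

In this section we show that parameter pieces are manifolds whose diffeomorphism type is constant in families. Put $R_t=\{(f,g):f\sim_tg\}$. We prove:

\begin{prop}\label{manifold}
Let $g_0\in Y_t(f_0)$, and let $k$ be the number of high critical points. Near $(f_0,g_0)$, the set $R_t$ is a complex submanifold of $\cP_d\times\cP_d$ of codimension $k$, both of its projections are submersions, and the conjugacy depends holomorphically on $(f,g)\in R_t$. In particular, $Y_t(f_0)$ is a complex manifold of dimension $m=d-1-k$.
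\end{prop}

For the second statement, let $D$ be a closed Euclidean ball, and let $x\mapsto(f_x,t_x)$ be a smooth family over $D$ with $t_x$ regular for $f_x$. Choose $\rho_0\in(1/d,1)$ so that
\begin{equation}\label{rho0}
\text{no interval } [d^j\rho_0t_x,\;d^jt_x],\ j\in\Z, \text{ contains a high critical height of } f_x.
\end{equation}
Any $\rho_0$ close enough to $1$ will do. For $n\geq0$, put $\tau_x=d^{-n}t_x$ and
$$\cE^n=\{(x,g): g\in Y_{t_x}(f_x),\ \ell(g)<\tau_x\},\qquad \rho(x,g)=\ell(g)/\tau_x.$$
Let $\cE^n_0$ be the fiber over the center of $D$. We allow a subgroup $\Gamma_0\subset\Gamma$ to act orthogonally on $D$, with $t_{\gamma x}=t_x$ and $\gamma f_x\sim_{t_x}f_{\gamma x}$.

\begin{prop}\label{bundle}
There is a $\Gamma_0$-equivariant diffeomorphism $\cE^n\simeq D\times\cE^n_0$ commuting with the projections to $D$. It can be chosen so that $1-\max(\rho,\rho_0)$ varies by a factor of at most $2$ on each slice $D\times\{y\}$.
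\end{prop}

\subsection{A normal form}\label{normal form}
Let $A_p(z)$ be holomorphic near $(p_0,c)$, and suppose $A_{p_0}=v+\zeta^{\mu+1}$ in a local coordinate $\zeta$ centered at $c$. By a theorem of Levinson \cite{Le}, there is a local coordinate $\zeta_p$, holomorphic in $p$ and with $\zeta_{p_0}=\zeta$, such that
$$A_p=v+\zeta_p^{\mu+1}+\sum_{i=0}^{\mu-1}a_i(p)\,\zeta_p^i$$
with holomorphic coefficients $a_i$.

Suppose two such polynomials with small coefficients differ by precomposition with a holomorphic map close to the identity on a fixed disk. Then they are equal. Indeed, both polynomials are unbranched outside a small disk, so the map extends by lifting to an automorphism of $\C$. It must be multiplication by a $(\mu+1)$st root of unity, and hence it is the identity.

\subsection{Proof of Proposition \ref{manifold}}
Let $\phi_0$ be the conjugacy from $f_0$ to $g_0$. By Lemma \ref{relation}(3), it extends a little below height $t$. Choose regular values $s_0>s_1>\cdots>s_q=t$ with $s_0>M(f_0)$ and $s_j<d\,s_{j+1}$. We prove the proposition for $R_{s_j}$ by induction on $j$. By symmetry it is enough to treat the first projection. For $j=0$, the B\"ottcher coordinates show that $R_{s_0}$ contains a neighborhood of $(f_0,g_0)$.

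Let $(f,g)\in R_{s_j}$ be close to $(f_0,g_0)$, with conjugacy $\phi$. To extend $\phi$ down to height $s_{j+1}$, we must solve
\begin{equation}\label{lift}
g\circ\widehat\phi=\phi\circ f
\end{equation}
there. By Lemma \ref{relation}(1), an extension is necessarily close to $\phi_0$. Conversely, a holomorphic solution extending $\phi$ preserves heights, so it is proper of degree one and is a conjugacy.

Away from the critical points of $f_0$, equation (\ref{lift}) has a unique solution close to $\phi_0$, and it is holomorphic in the parameters. Let $c$ be a critical point of $f_0$ of multiplicity $\mu$ with height in $(s_{j+1},s_j)$. Near $c$, the two families $f$ and $\phi^{-1}\circ g\circ\phi_0$ agree at the base parameter. Put them in normal form, starting from the same coordinate $\zeta$. Let $a_c(f)$ and $b_c(f,g)$ in $\C^\mu$ be the coefficient vectors. By \S\ref{normal form}, the solution extends over a neighborhood of $c$ exactly when $a_c=b_c$, and it is then holomorphic in the parameters. Thus the equations $a_c=b_c$ cut out $R_{s_{j+1}}$ in $R_{s_j}$.

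It remains to show that $g\mapsto(b_c(f_0,g))_c$ is a submersion at $g_0$ on the manifold $\{g:f_0\sim_{s_j}g\}$. Modify $g_0$ in a small disk around each point $\phi_0(c)$ by requiring
$$\phi_0^{-1}\circ F_\lambda\circ\phi_0=f_0(c)+\zeta^{\mu+1}+\chi(\zeta)\sum_{i=0}^{\mu-1}\lambda_{c,i}\,\zeta^i,$$
where $\chi$ is a smooth cutoff function equal to $1$ near $0$. Lemma \ref{surgery} with $\tau=s_j$ gives a holomorphic family $g_\lambda$ with $f_0\sim_{s_j}g_\lambda$, the conjugacy being $\psi_\lambda\circ\phi_0$. Since $\psi_\lambda$ is conformal near $\phi_0(c)$, uniqueness of the normal form gives $b_c(f_0,g_\lambda)=(\lambda_{c,i})_i$. So the map has a local section.
\qed

\subsection{Proof of Proposition \ref{bundle}}
Near a point of $\cE^n$, Lemma \ref{relation}(3) lets us replace $t_x$ by a constant. Proposition \ref{manifold} then shows that $\cE^n$ is a manifold and that $\cE^n\to D$ is a submersion. The fibers are not compact, so we need a connection whose horizontal paths do not escape.

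Fix $(x,g)\in\cE^n$. Call a low critical point $c$ of $g$ {\em marginal} if $\rho_c:=G_g(c)/\tau_x\geq\rho_0$. Let $\alpha_c$ be the differential at $(x,g)$ of the function $(x',g')\mapsto G_{g'}(c)/\tau_{x'}$, with $c$ held fixed. It varies continuously with $(x,g,c)$. By Lemma \ref{derivative}, it gives the rate of change of $\rho_c$ along any smooth path.

We claim that the forms $\alpha_c$, for distinct marginal points $c$, are linearly independent on the tangent space of the fiber. Given $c$, apply Lemma \ref{surgery} with $\tau=\tau_x$ to $F_\lambda=g+\lambda\chi$, where $\chi$ is supported in a small disk and equals $1$ near $c$. The family $g_\lambda$ lies in the fiber. For each marginal point $c'$, the corresponding critical point of $g_\lambda$ has height $G_g(F_\lambda(c'))/d$. This is constant if $c'\neq c$. For $c'=c$ it equals $G_g(g(c)+\lambda)/d$. The forward orbit of $g(c)$ lies above height $\tau_x$, and by (\ref{rho0}) it avoids the high critical points. So $G_g$ has nonzero gradient at $g(c)$, which proves the claim.

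By the claim, at each point of $\cE^n$ there is a linear lift $H:T_xD\to T_{(x,g)}\cE^n$ with $\alpha_c\circ H=0$ for all marginal $c$. Fix $\eps>0$. Any smooth local extension of $H$ satisfies, on a smaller neighborhood,
\begin{equation}\label{slow}
|\alpha_c(Hv)|\leq\eps\,(1-\rho_c)\,|v|\quad\text{for all } v \text{ and all marginal } c.
\end{equation}
Here we use that a limit of marginal points is marginal. Condition (\ref{slow}) is convex and $\Gamma_0$-invariant. A partition of unity followed by averaging therefore gives an invariant connection satisfying (\ref{slow}) everywhere.

Along the horizontal lift of a unit speed path, we can follow each critical point continuously. By (\ref{slow}), the function $\log(1-\max(\rho,\rho_0))$ is $\eps$-Lipschitz along the lift. The sets $\{\rho\leq\rho_1\}$ with $\rho_1<1$ are compact, so the lift exists along the whole path. Parallel transport along the radii of $D$ gives the trivialization. The last assertion holds once $\eps\diam D\leq\log2$.
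\qed

\bigskip\bigskip
\begin{center}\textsc{{\bf II. The space of basins}}\end{center}

\section{Contracting a parameter piece}\label{sec:cells}

In this section we prove the main step toward Theorems \ref{main1} and \ref{main2}.

\begin{theorem}\label{contraction}
Let $Y=Y_t(f)$ be a parameter piece, let $\Gamma_0\subset\Gamma$ be its stabilizer, and let $L\subset Y$ be compact. There is a $\Gamma_0$-invariant smooth vector field on $Y$, with compact support, whose flow converges uniformly on $L$ to a single point as time tends to $+\infty$. This point is fixed by $\Gamma_0$.
\end{theorem}

We first treat the case where the level curves have long collars.

\begin{prop}\label{collar}
There is an absolute constant $T$ with the following property. Suppose that $t/d<t_1\leq t-T$, that $\ell(f)\leq t_1$, and that all values in $[dt_1,dt]$ are regular for $f$. Then Theorem \ref{contraction} holds for $L=\{g\in Y:\ell(g)\leq t_1\}$.
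\end{prop}

The proof completes the restriction of $g$ to each component of $\{G_g<t\}$ to a polynomial. Completions of this kind appear in the local models of \cite{DP:basins} and in the sausages of \cite{Ca}. Here they will serve as holomorphic coordinates on part of $Y$.

\subsection{Model polynomials}
Let $g\in Y$. Each component $U$ of $\{G_g<t\}$ is a Jordan domain with analytic boundary. It maps properly, with some degree $d_U$, onto a component $V$ of $\{G_g<dt\}$, and $\sum_U(d_U-1)=m$. Choose orientation-preserving parametrizations $w_V:\del V\to S^1$ and $w_U:\del U\to S^1$, proportional to arclength in the flat metric, so that
$$w_V\circ g=w_U^{d_U}.$$
We make these choices for $f$ and transport them to every $g\in Y$ by the conjugacy. In the same way we identify the components for $g$ with those for $f$.

Glue $\{|w|\geq1\}$ to $\overline U$ by $w_U$. The resulting surface is a plane, and it has a unique global coordinate $z_U$ with $z_U=w+O(1/w)$ at infinity. Define $z_V$ likewise. The map $g|U$ extends by $w\mapsto w^{d_U}$, and in these coordinates it becomes a monic centered polynomial $p_U$ of degree $d_U$. When $d_U=1$ this means $p_U(z)=z$. We obtain a map
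$$\Psi:Y\to\prod_U\cP_{d_U}\simeq\C^m,\qquad\Psi(g)=(p_U)_U.$$
By Proposition \ref{manifold}, applied just below height $t$, the gluing maps depend holomorphically on $g$. So do the normalized coordinates, by the Ahlfors--Bers theorem. Thus $\Psi$ is holomorphic.

An element of $\Gamma_0$ permutes the boundary curves and rotates their parametrizations, in a way that does not depend on $g$. So $\Psi$ is equivariant for an action of $\Gamma_0$ that permutes the factors and makes substitutions $p_U(z)\mapsto\beta^{-d_U}p_U(\beta z)$ with $|\beta|=1$.

Let $\cO$ be the set of tuples $(p_U)$ all of whose critical values lie in $\{|z|<1/4\}$, and put $Z=\Psi^{-1}(\cO)$. The flow
\begin{equation}\label{scaling}
p_U(z)\longmapsto e^{-ud_U}p_U(e^uz),\qquad u\geq0,
\end{equation}
preserves $\cO$, commutes with $\Gamma_0$, and contracts compact sets to the point $(z^{d_U})_U$. In particular $\cO$ is connected.

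\subsection{Long collars}
Assume the hypotheses of Proposition \ref{collar}, and put $r=e^{-d(t-t_1)}$. By taking $T$ large we make $r$ as small as we please. We use two consequences of the area theorem. If $h(w)=w+O(1/w)$ is univalent on $\{|w|>r\}$, then
\begin{equation}\label{area}
h(\{|w|>r\})\supset\{|z|>2r\},\qquad |h(w)-w|\leq2r^2/|w|\ \text{ for }|w|\geq2r.
\end{equation}

\begin{lemma}\label{proper}
The set $Z$ contains $\{\ell\leq t_1\}$ and is relatively compact in $Y$.
\end{lemma}

\proof
The set $V\cap\{G_g>dt_1\}$ lies in $X_t(g)$. It is a flat cylinder of height $d(t-t_1)$ whose circumference is at most $2\pi$ and is independent of $g$. So the coordinate $w$ extends inward over this cylinder, at least as far as $|w|=r$, and $z_V$ is a univalent function of $w$ on $\{|w|>r\}$. By (\ref{area}),
\begin{equation}\label{core}
V\cap\{G_g\leq dt_1\}\subset\{|z_V|\leq2r\}.
\end{equation}
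This proves the first statement. Also by (\ref{area}), we have $|z_V|>1/4$ wherever $|w|\geq1/2$. So for $g\in Z$ the critical values of $g|U$ lie a definite height below $dt$. Hence $\sup_Z\ell<t$.
\qed

\begin{lemma}\label{injective}
The map $\Psi$ is injective on $Z$.
\end{lemma}

\proof
We use a pullback argument in the manner of Thurston and Sullivan. Let $g_1,g_2\in Z$ have the same image $(p_U)$, and let $\phi:\overline{X_t(g_1)}\to\overline{X_t(g_2)}$ be the conjugacy. It has a quasiconformal extension $\Phi$ to the plane. Let $\kappa<1$ be the norm of the Beltrami coefficient of $\Phi$. We show that if $\kappa>0$, there is another extension with norm at most $\kappa/2$.

Extend $\Phi|V$ by the identity on $\{|w|\geq1\}$. In the coordinates $z_V$ for $g_1$ and $g_2$, this is a quasiconformal map $\Phi_V(z)=z+O(1/z)$ of the plane. By (\ref{core}), its Beltrami coefficient $\nu$ is supported in $\{|z|\leq2r\}$. The normalized solutions for the coefficients $\xi\nu/\kappa$, with $|\xi|<1$, depend holomorphically on $\xi$. They satisfy (\ref{area}) with $2r$ in place of $r$. The Schwarz lemma in the variable $\xi$ gives
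$$|\Phi_V(z)-z|\leq8\kappa r^2/|z|\qquad\text{for }|z|\geq4r.$$

Fix a smooth function $\chi$ equal to $0$ on $\{|z|\leq1/4\}$ and to $1$ on $\{|z|\geq1/2\}$. By Cauchy's estimate, the derivative of $\chi\cdot(\Phi_V-\id)$ has norm at most $C\kappa r^2$, where $C$ is an absolute constant. For $r$ small, the maps
$$\Phi_V^u=\id+u\,\chi\cdot(\Phi_V-\id),\qquad0\leq u\leq1,$$
are therefore diffeomorphisms of the plane with Beltrami coefficients of norm at most $\kappa/2$. They are the identity on a disk containing the critical values of $p_U$. So this isotopy lifts through $p_U$ to an isotopy starting at the identity. Let $H_U$ be its final map. Then
$$p_U\circ H_U=\Phi_V^1\circ p_U,$$
and by continuity along the isotopy $H_U$ is tangent to the identity at infinity.

By (\ref{area}), we have $\Phi^1_V=\Phi_V$ on the glued region $\{|w|\geq1\}$. Over this region, the identity in the coordinate $w$ is another lift tangent to the identity at infinity, so it agrees with $H_U$. Hence $H_U$ maps the component $U$ for $g_1$ onto the component $U$ for $g_2$, with boundary values $\phi$. Together the maps $H_U$ give the required extension.

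Repeating the step, we find extensions of $\phi$ with dilatation tending to $1$. They all have the form $z+O(1/z)$, so they converge to the identity. Thus $\phi=\id$ and $g_1=g_2$.
\qed

\subsection{Proof of Proposition \ref{collar}}
By the two lemmas, $\Psi:Z\to\cO$ is a proper injective holomorphic map between manifolds of dimension $m$. Since $f\in Z$ and $\cO$ is connected, it is a biholomorphism. Transport the vector field generating (\ref{scaling}) to $Z$. The forward orbit of $L$ has compact closure in $Z$. Multiply the field by a $\Gamma_0$-invariant smooth function that has compact support in $Z$ and equals $1$ on this closure.
\qed

\subsection{Proof of Theorem \ref{contraction}}
Choose $\rho_0$ satisfying (\ref{rho0}) for $(f,t)$, so close to $1$ that $\ell\leq\rho_0t$ on $L\cup\{f\}$. Put $\rho_1=(1+\rho_0)/2$, and choose $s>1$ with $(1-\rho_1)st\geq T$. The same $\rho_0$ satisfies (\ref{rho0}) for the whole family $(S_uf,ut)$ with $1\leq u\leq s$. Apply Proposition \ref{bundle} to this family, with $n=0$ and with $\Gamma_0$ acting trivially on the interval. It gives an equivariant diffeomorphism
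$$Y_t(f)\longrightarrow Y_{st}(S_sf)$$
that carries $L$ into $\{\ell\leq\rho_1st\}$. Proposition \ref{collar} applies to the target, with $t_1=\rho_1st$. Pull back the vector field that it provides.
\qed

\section{Shrinking the fibers}\label{sec:shrinking}

In this section we prove Theorems \ref{main1} and \ref{main2}.

\subsection{Product neighborhoods}\label{product}
Let $f\in\cP_d$ have exactly $k$ escaping critical points. Choose a regular $t$ below all of their heights. Let $Y=Y_t(f)$, with stabilizer $\Gamma_0$, and note that $Y$ contains the fiber of $\tpi$ through $f$. By Theorem \ref{contraction}, the group $\Gamma_0$ fixes a point $f_0\in Y$. Let $D$ be a small invariant closed ball about $0$ in a $\Gamma_0$-invariant complex subspace complementary to $T_{f_0}Y$. Put $f_x=f_0+x$ and $t_x=t$ for $x\in D$, and form the bundles $\cE^n$ of Proposition \ref{bundle}.

\begin{lemma}\label{embedding}
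If $D$ is small, then $(x,g)\mapsto g$ is injective on $\cE^0$ and is an open embedding over the interior of $D$. Its image is disjoint from its translates by elements of $\Gamma\setminus\Gamma_0$.
\end{lemma}

\proof
If $(v,0)$ is tangent to $R_t$ at $(f_0,f_0)$, then $v$ is tangent to $Y$. So the map is an immersion at $(0,f_0)$, and it is injective near that point. If $(x,g)$ and $(x',g)$ lie in $\cE^0$, then so do $(x,f_x)$ and $(x',f_x)$, and hence $x=x'$ for $D$ small. Over the interior of $D$, we now have an injective holomorphic map between manifolds of dimension $d-1$, which is an open embedding.

If the image meets its translate by $\gamma$ for arbitrarily small $D$, then $\gamma f_0\sim_tf_0$ by Lemma \ref{relation}(1). So $\gamma\in\Gamma_0$.
\qed

\medskip
We regard $\cE^0\supset\cE^1\supset\cdots$ as subsets of $\cP_d$. By Lemma \ref{relation}, taking first $t$ and then $D$ small puts the closure of $\cE^0$ in any prescribed neighborhood of the fiber through $f$.

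\subsection{Proof of Theorem \ref{main2}}
A parameter piece is a complex $m$-manifold by Proposition \ref{manifold}. By Theorem \ref{contraction}, each of its compact subsets is carried into a coordinate ball by a diffeomorphism, and so lies in a relatively compact open cell. The piece is therefore an increasing union of open $2m$-cells. By a theorem of Brown \cite{Br}, such a union is an open $2m$-cell.

Let $F$ be a fiber of $\tpi$. By \S\ref{product} and Proposition \ref{bundle}, it has arbitrarily small neighborhoods homeomorphic to $\operatorname{int}D\times Y\simeq\C^{d-1}$. Each of these contains a closed cell with $F$ in its interior, so $F$ is cellular. The flow of Theorem \ref{contraction} contracts $F$ to a point within $Y$ and commutes with the stabilizer of $F$. It descends to $\cM_d$, which shows that the fibers of $\pi$ are cell-like.
\qed

\subsection{Local shrinking}
Let $\Omega\subset\tB_d$ be open and $\Gamma$-invariant. We measure distances in $\Omega$ and in $\tpi^{-1}(\Omega)$ using metrics on their one-point compactifications.

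\begin{lemma}\label{local shrinking}
Let $f\in\tpi^{-1}(\Omega)$ have exactly $k$ escaping critical points. There is a compact union of fibers $A\subset\tpi^{-1}(\Omega)$ such that:
\begin{enumerate}
\item $A$ contains all polynomials near $f$ with exactly $k$ escaping critical points;
\item for every $\eps>0$ there is a $\Gamma$-equivariant homeomorphism $h$ of $\tpi^{-1}(\Omega)$, with compact support, such that $\dist(\tpi\circ h,\tpi)<\eps$ and $\diam h(F)<\eps$ for every fiber $F\subset A$.
\end{enumerate}
\end{lemma}

\proof
Choose $t$ and $D$ as in \S\ref{product}, with the closure of $\cE^0$ contained in $\tpi^{-1}(\Omega)$. Let $D'$ be the concentric ball of half the radius, and put
$$A=\{g\in\cE^0: g \text{ lies over } D' \text{ and } \ell(g)=0\}.$$
This is a compact union of fibers satisfying (1), and it lies in every $\cE^n$.

Fix $n$ and put $\tau=d^{-n}t$. If $g$ lies in the fiber of $\cE^n$ over $x$, then $\tau$ is regular for $g$, and $Y_\tau(g)$ is contained in that fiber. It is connected by Theorem \ref{main2}, and it is open in the fiber because the dimensions agree. Distinct pieces at height $\tau$ are disjoint. So the components of the fibers of $\cE^n\to D$ are exactly the pieces $Y_\tau(g)$.

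Identify $\cE^n$ equivariantly with $D\times\cE^n_0$. Then $A\subset D'\times L$ for some compact invariant set $L$, which meets finitely many components of $\cE^n_0$. Apply Theorem \ref{contraction} to one such component in each $\Gamma_0$-orbit, and transport the vector fields by $\Gamma_0$. This gives an equivariant flow $\theta_u$ on $\cE^n_0$, with compact support, that contracts the part of $L$ in each component to a point.

Let $\chi$ be a radial cutoff function on $D$, equal to $1$ on $D'$ and to $0$ near $\del D$. Put
$$h(x,y)=(x,\;\theta_{u\chi(x)}(y)).$$
By Lemma \ref{embedding}, we can extend $h$ equivariantly to the translates of $\cE^n$, and by the identity elsewhere. We have $h(g)\sim_\tau g$ for all $g$, and the support of $h$ lies in a compact set independent of $n$. By (\ref{small}), a large choice of $n$ gives $\dist(\tpi\circ h,\tpi)<\eps$ for all $u$. Each fiber $F\subset A$ lies in a single piece at height $\tau$. A large choice of $u$ then gives $\diam h(F)<\eps$, uniformly in $F$.
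\qed

\subsection{A shrinking criterion}
The homeomorphism $h$ may enlarge fibers outside $A$. The following form of Bing's shrinking criterion shows that this does no harm. The proof is the Baire category argument found in \cite{Ed}; see \cite{Da} for background.

\begin{lemma}\label{Bing}
Let $q:P\to B$ be a continuous surjection of compact metric spaces, and let $\cH$ be a group of homeomorphisms of $P$. Suppose that $B$ is the union of countably many compact sets $B_i$ with this property: for each $\eps>0$ there is $h\in\cH$ with $\dist(q\circ h,q)<\eps$ and $\diam h(q^{-1}(b))<\eps$ for all $b\in B_i$. Then homeomorphisms are dense in the uniform closure of $q\circ\cH$.
\end{lemma}

\proof
The closure $Q$ is a complete metric space of surjections $P\to B$. By compactness, the set
$$Q_{i,j}=\{q'\in Q:\diam q'^{-1}(b)<1/j\text{ for all }b\in B_i\}$$
is open. It is also dense. Given $h_0\in\cH$, take $h$ as in the hypothesis and put $q'=q\circ h^{-1}\circ h_0$. Then $q'$ is $\eps$-close to $q\circ h_0$. Its fibers over $B_i$ are the sets $h_0^{-1}h(q^{-1}(b))$, which have diameter less than $1/j$ when $\eps$ is small. By Baire's theorem $\bigcap Q_{i,j}$ is dense, and its elements are continuous bijections.
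\qed

\subsection{Proof of Theorem \ref{main1}}
Let $\Omega\subset\tB_d$ be open and $\Gamma$-invariant. The proper map $\tpi:\tpi^{-1}(\Omega)\to\Omega$ extends to a map $q$ between the one-point compactifications. Let $\cH$ be the group of equivariant homeomorphisms fixing the added point.

For each $k$, countably many of the sets $A$ from Lemma \ref{local shrinking} cover the polynomials in $\tpi^{-1}(\Omega)$ with exactly $k$ escaping critical points, by property (1) and second countability. Their images, together with the added point, satisfy the hypothesis of Lemma \ref{Bing}. Hence $\tpi$ is a limit of equivariant homeomorphisms $\tpi^{-1}(\Omega)\to\Omega$, uniformly on compact sets.

Taking quotients by $\Gamma$ proves the statement for every open subset of $\cB_d$. For an arbitrary open subset of $\tB_d$, use the same argument with $\Gamma$ replaced by the trivial group.
\qed

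\bigskip\bigskip
\begin{center}\textsc{{\bf III. The connectedness locus}}\end{center}

\section{Combinatorial neighborhoods}\label{sec:nbhds}

From now on, $f\in\cC_d$ is at most finitely renormalizable, in the sense of \cite{KvS}, and has only repelling cycles in $\C$. Its Julia set $J$ equals its filled Julia set. In this section we prove:

\begin{theorem}\label{nbhds}
There is a decreasing sequence of open neighborhoods $N_n$ of $f$ in $\cP_d$, each invariant under stretching and inner deformation, such that
\begin{enumerate}
\item $\bigcap_n\overline{N_n}=\bigcap_nN_n$, and
\item this intersection meets $\cC_d$ in a finite set.
\end{enumerate}
\end{theorem}

\noindent
Below, the word {\em preperiodic} includes periodic points.

\subsection{Rigidity}
We use the theorems of Kozlovski and van Strien \cite[\S1]{KvS} in the following form.
\begin{enumerate}
\item[(K1)] The set $J$ is locally connected, and so is a dendrite.
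\item[(K2)] Every nondegenerate arc in $J$ contains a preperiodic point.
\item[(K3)] If $g\in\cC_d$ has only repelling cycles, and the same pairs of rational rays land together for $g$ as for $f$, then $g$ is affinely conjugate to $f$.
\end{enumerate}
Property (K2) holds because each point of $J$ lies in arbitrarily small puzzle pieces, whose boundaries meet $J$ in preperiodic points. For (K3), they prove that $f$ and $g$ are quasiconformally conjugate and that $J$ carries no invariant line field. The conjugacy is then a hybrid equivalence, so the maps are affinely conjugate \cite{DH2}. Finite renormalizability enters only through these three properties.

We also use standard facts about external rays \cite{DH1,Mi}. Each preperiodic point $z\in J$ is the landing point of a finite nonzero number of rays, all rational. These rays separate the finitely many components of $J\setminus\{z\}$ from one another.

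\begin{lemma}\label{many}
Every nondegenerate arc in $J$ meets the grand orbits of infinitely many cycles.
\end{lemma}

\proof
Suppose that every preperiodic point of an arc $I\subset J$ eventually maps into one finite union of cycles $\Pi$. Say that an arc {\em covers} an arc $A$ if some iterate $f^n$, $n\geq0$, maps a subarc of it homeomorphically onto $A$. This relation is transitive.

Let $\alpha\in\Pi$, and let $E$ be a component of $J\setminus\{\alpha\}$. Any two arcs from $\alpha$ into $E$ share an initial segment. Take an iterate of $f$ that fixes the rays at $\alpha$. Its local inverse contracts toward $\alpha$, and so maps a sufficiently short such segment $A_E$ into itself. The successive images of $A_E$ shrink to $\alpha$. Hence every arc from $\alpha$ into $E$ covers $A_E$. There are finitely many of these arcs $A_E$.

A locally injective path in a dendrite is injective. So $f^n$ is injective on any arc of $J$ with no critical point of $f^n$ in its interior. By (K2), any arc covered by $I$ contains an iterated preimage of a point of $\Pi$, and therefore covers some $A_E$.

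Among the arcs $A_E$ covered by $I$, choose one, $A$, that covers the fewest of the arcs $A_E$. Then each $A_E$ covered by $A$ covers $A$ in turn. So every nondegenerate subarc of $A$ covers $A$. In particular, $A$ has two disjoint subarcs, each mapped homeomorphically onto $A$ by an iterate. This gives infinitely many periodic points in $A$. They all belong to $\Pi$, a contradiction.
\qed

\subsection{Stable angles}
Let $g\in\cP_d$. An external ray of $g$ is {\em unbroken} if it descends to height zero without meeting a critical point of $G_g$. An unbroken rational ray lands at a preperiodic point whose cycle is repelling or parabolic. Call a rational angle {\em stable} for $g$ if its ray is unbroken, the cycle is repelling, and the orbit of the landing point contains no critical point.

A stable angle remains stable for nearby polynomials, and its landing point is the holomorphic continuation of the preperiodic point; see \cite{DH1} and \cite[Appendix B]{GM}. In particular, whether two stable rays land together is a locally constant property of $g$.

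\begin{lemma}\label{unstable}
The rational angles that are not stable for $g$ lie in finitely many grand orbits of multiplication by $d$.
\end{lemma}

\proof
The angle of a broken ray lies in the grand orbit of the external angle of a high iterate of an escaping critical point. Any other unstable ray eventually maps to a periodic ray landing on a parabolic cycle, or on a cycle onto which some critical point falls. There are finitely many such cycles. The periodic rays landing on one of them have a common period, so they are finite in number.
\qed

\medskip
Let $\Theta_n$ be the finite set of angles with denominator at most $n$ that are stable for $f$. Define $N_n$ to be the set of $g\in\cP_d$ for which all angles in $\Theta_n$ are stable and the same pairs of them land together as for $f$. These sets form a decreasing sequence of open neighborhoods of $f$. They are invariant under stretching and inner deformation, since both are given by topological conjugacies preserving the external rays.

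\subsection{Corresponding puzzles}
Fix $g\in\bigcap_n\overline{N_n}$. Its Julia set need not be connected. Call a preperiodic point of $f$ {\em good} if the angles of all rays landing on its grand orbit are stable for both $f$ and $g$. By Lemma \ref{unstable}, only finitely many grand orbits of preperiodic points fail to be good. By Lemma \ref{many}, any two points of $J$ are separated by the rays landing at some good point. This point can be chosen outside any given finite collection of grand orbits.

If two angles are stable for both $f$ and $g$, they land together for $g$ if and only if they do for $f$. To see this, take $n$ so large that $\Theta_n$ contains them, and approximate $g$ by an element of $N_n$.

Let $\Pi$ be a nonempty finite forward-invariant set of good points. Let $\Lambda_n$ be the union of the closed rays of $f$ landing on $f^{-n}(\Pi)$. Let $\Lambda_n^g$ be the union of the closed rays of $g$ with the same angles. Then $\Lambda_n=f^{-n}(\Lambda_0)$ and $\Lambda_n^g=g^{-n}(\Lambda_0^g)$.

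The components of $\C\setminus\Lambda_n$ and of $\C\setminus\Lambda_n^g$ are the {\em puzzle pieces} of depth $n$. Each is an unbounded simply connected domain, determined by the set of angles that it occupies near infinity. These sets of angles are the same for $f$ and $g$, so each piece $P$ for $f$ has a counterpart $P^g$. Pieces of depth $n+1$ map properly onto pieces of depth $n$, and the degrees can be read from the angles. The correspondence therefore preserves inclusions, images and degrees. It also preserves the property that the closure of a piece misses the rays of depth zero.

For $z\in J$ outside the grand orbit of $\Pi$, let $P_n(z)$ be the piece of depth $n$ containing $z$. The set $\overline{P_n(z)}\cap J$ is connected. Indeed, the arc joining $z$ to another of its points cannot meet $\Lambda_n$ at an interior point, since the rays landing there would separate the two endpoints.

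\begin{lemma}\label{landing}
Let $z$ be a preperiodic point of $f$, and let $\Theta(z)$ be the set of angles of the rays landing at $z$.
\begin{enumerate}
\item If the orbit of $z$ contains no critical point, then the angles in $\Theta(z)$ are stable for $g$, and their rays land at a common point $z_g$.
\item If $g\in\cC_d$, then these rays land at a common point $z_g$ in every case.
\item The map $z\mapsto z_g$ is injective where it is defined.
\end{enumerate}
\end{lemma}

\proof
Let $y=f^j(z)$ be periodic, and let $p$ be a common period of its rays. Choose a small disk $\Delta$ about $y$ on which the branch of $f^{-p}$ fixing $y$ is a univalent contraction. Take $\Delta$ so small that the component of $f^{-j}(\Delta)$ containing $z$ has no critical point of $f^j$, except possibly $z$. By compactness of $J\setminus\Delta$, we can choose $\Pi$ outside the grand orbit of $z$ so that $\overline{P_0(y)}\cap J\subset\Delta$.

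The connected sets $\overline{P_{ip}(y)}\cap J$ lie in the successive images of $\Delta$ under the inverse branch, so they shrink to $y$. All critical points of the iterates of $f$ lie in $J$. Hence $f^{ip}:P_{ip}(y)\to P_0(y)$ has degree one. For large $i$, the closure of $P_{ip}(y)$ misses $\Pi$, and therefore misses $\Lambda_0$. Replacing $p$ by a multiple, we may assume this holds for $i=1$.

It follows that $g^p$ has a univalent inverse branch
$$\sigma:P_0^g(y)\to P_p^g(y),\qquad\text{with }\overline{P_p^g(y)}\subset P_0^g(y).$$
For any $R>M(g)$, the set $P_0^g(y)\cap\{G_g<R\}$ is a bounded simply connected domain, and $\sigma$ maps it into a compact subset of itself. By the Schwarz lemma, the iterates of $\sigma$ converge uniformly there to a fixed point $y_g$, which is repelling for $g^p$. In particular, writing $K(g)$ for the filled Julia set,
\begin{equation}\label{nest}
K(g)\cap\bigcap_iP_{ip}^g(y)=\{y_g\}.
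\end{equation}
For $\theta\in\Theta(y)$, the part of the $g$-ray of angle $\theta$ near infinity lies in $P_p^g(y)$, and $g^p$ maps it into itself. Applying $\sigma$ repeatedly shows that the ray is unbroken and lands at $y_g$.

Now consider the proper maps
$$g^j:P_{j+ip}^g(z)\to P_{ip}^g(y),\qquad i\geq0.$$
They all have the same degree $e$, namely the local degree of $f^j$ at $z$. If $e=1$, the inverse branch carries the rays landing at $y_g$ to unbroken rays with angles $\Theta(z)$. These land at a common point where $g^j$ is locally injective. This proves (1).

Suppose $g\in\cC_d$ and $e>1$. Since the degree does not depend on $i$, the critical points of $g^j$ in $P_j^g(z)$ lie in all of the pieces $P_{j+ip}^g(z)$. They also lie in $K(g)$, so by (\ref{nest}) they all map to $y_g$. By the Riemann--Hurwitz formula, $y_g$ has exactly one preimage in $P_j^g(z)$. The rays with angles $\Theta(z)$ must land there. This proves (2).

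The argument works for any larger choice of $\Pi$ outside the grand orbit of $z$, and it shows that $z_g\in P_0^g(z)$. Given two distinct preperiodic points, choose a set $\Pi$ that works for both and contains a good point separating them. This proves (3).
\qed

\subsection{Proof of Theorem \ref{nbhds}}
Let $g\in\bigcap_n\overline{N_n}$. Parts (1) and (3) of Lemma \ref{landing} show that $g\in N_n$ for all $n$. This proves the first statement.

For each $p$, the $d^p$ fixed points of $f^p$ are distinct. The map $z\mapsto z_g$ commutes with the dynamics, so it sends them to $d^p$ distinct repelling fixed points of $g^p$. Hence all cycles of $g$ in $\C$ are repelling. If $g\in\cC_d$, then parts (2) and (3) of the lemma show that the same pairs of rational rays land together for $g$ as for $f$. By (K3), $g$ belongs to the finite set $\Gamma f$.
\qed

\section{Local connectivity}\label{sec:lc}

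In this final section we prove Theorem \ref{main3}. The continua in the following lemma play the role that impressions of arcs of prime ends play in the plane.

\begin{lemma}\label{impression}
Let $N\subset\cP_d$ be open and invariant under stretching and inner deformation. For every component $W$ of $N\setminus\cC_d$, the set $\overline W\cap\cC_d$ is a continuum.
\end{lemma}

\proof
Both deformations are realized along paths in $N\setminus\cC_d$, so $W$ is invariant under them. We claim that $W_r=W\cap\{M<r\}$ is connected for every $r>0$.

Let $g,h\in W_r$. They are joined by a path in $W$, so they lie in one component $E$ of $W_R$ for some $R>r$. Inner deformation preserves $M$, and hence preserves $E$. By Lemma \ref{connected}, $S_{r/R}E$ is a connected subset of $W_r$. It is joined to $g$ and to $h$ by segments of their stretching paths, which lie in $W_r$. This proves the claim.

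Since $M$ is proper, $\overline W\cap\cC_d=\bigcap_{r>0}\overline{W_r}$ is a nested intersection of continua.
\qed

\subsection{Proof of Theorem \ref{main3}}
Take the neighborhoods $N_n$ of Theorem \ref{nbhds}. Let $B$ be an arbitrarily small open ball centered at $f$ whose boundary misses the finite set $\cC_d\cap\bigcap_n\overline{N_n}$. By compactness there is an $n$ with
\begin{equation}\label{miss}
\overline{N_n}\cap\cC_d\cap\del B=\emptyset.
\end{equation}
By Theorem \ref{nbhds}(1) and compactness of $\{M=1\}$, there is an $n'\geq n$ with
$$\overline{N_{n'}}\cap\{M=1\}\subset N_n\setminus\cC_d.$$
If a component of $N_n\setminus\cC_d$ meets $N_{n'}$, then by stretching it meets the compact set on the left. These components are open and disjoint. So only finitely many of them, say $W_1,\ldots,W_q$, meet $N_{n'}$.

By Lemma \ref{impression}, the sets $L_i=\overline{W_i}\cap\cC_d$ are continua. They cover $\del\cC_d\cap N_{n'}$. Let $L$ be the union of $\{f\}$ with those $L_i$ that contain $f$. It is a connected subset of $\cC_d$, and by (\ref{miss}) it lies in $B$. Choose a ball $B'\subset B\cap N_{n'}$, centered at $f$, that misses the remaining sets $L_i$. Then $\del\cC_d\cap B'\subset L$.

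For any $g\in\cC_d\cap B'$, the straight segment from $g$ to $f$ stays in $\cC_d$ until it first meets $\del\cC_d\cup\{f\}$, and at that point it lies in $L$. Therefore $L\cup(\cC_d\cap B')$ is a connected neighborhood of $f$ in $\cC_d$ contained in $B$.

The projection $\cP_d\to\cM_d$ is open, so the conclusion holds for the connectedness locus in $\cM_d$ as well.
\qed

\begin{thebibliography}{AKLS}

\bibitem[AKLS]{AKLS} A. Avila, J. Kahn, M. Lyubich, and W. Shen. Combinatorial rigidity for unicritical polynomials. {\em Ann. of Math.} {\bf 170} (2009), 783--797.

\bibitem[BH1]{BH1} B. Branner and J. H. Hubbard. The iteration of cubic polynomials. I. The global topology of parameter space. {\em Acta Math.} {\bf 160} (1988), 143--206.

\bibitem[BH2]{BH2} B. Branner and J. H. Hubbard. The iteration of cubic polynomials. II. Patterns and parapatterns. {\em Acta Math.} {\bf 169} (1992), 229--325.

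\bibitem[Br]{Br} M. Brown. The monotone union of open $n$-cells is an open $n$-cell. {\em Proc. Amer. Math. Soc.} {\bf 12} (1961), 812--814.

\bibitem[Ca]{Ca} D. Calegari. Sausages and butcher paper. arXiv:2105.11265.

\bibitem[Da]{Da} R. J. Daverman. {\em Decompositions of Manifolds}. Academic Press, 1986.

\bibitem[DP1]{DP:basins} L. DeMarco and K. Pilgrim. Polynomial basins of infinity. {\em Geom. Funct. Anal.} {\bf 21} (2011), 920--950.

\bibitem[DP2]{DP:class} L. DeMarco and K. Pilgrim. The classification of polynomial basins of infinity. arXiv:1107.1091.

\bibitem[DH1]{DH1} A. Douady and J. H. Hubbard. {\em \'Etude dynamique des polyn\^omes complexes}, I and II. Publ. Math. Orsay, 1984--1985.

\bibitem[DH2]{DH2} A. Douady and J. H. Hubbard. On the dynamics of polynomial-like mappings. {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 18} (1985), 287--343.

\bibitem[DF]{DF} R. Dujardin and C. Favre. Distribution of rational maps with a preperiodic critical point. {\em Amer. J. Math.} {\bf 130} (2008), 979--1032.

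\bibitem[Ed]{Ed} R. D. Edwards. The topology of manifolds and cell-like maps. In {\em Proceedings of the International Congress of Mathematicians (Helsinki, 1978)}, 111--127.

\bibitem[GM]{GM} L. Goldberg and J. Milnor. Fixed points of polynomial maps. II. Fixed point portraits. {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 26} (1993), 51--98.

\bibitem[Hu]{Hu} J. H. Hubbard. Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz. In {\em Topological Methods in Modern Mathematics}, Publish or Perish, 1993, 467--511.

\bibitem[In]{In} H. Inou. Combinatorics and topology of straightening maps II: discontinuity. arXiv:0903.4289.

\bibitem[Ki]{Ki} J. Kiwi. Combinatorial continuity in complex polynomial dynamics. {\em Proc. London Math. Soc.} {\bf 91} (2005), 215--248.

\bibitem[KvS]{KvS} O. Kozlovski and S. van Strien. Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials. {\em Proc. London Math. Soc.} {\bf 99} (2009), 275--296.

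\bibitem[La]{La} P. Lavaurs. {\em Syst\`emes dynamiques holomorphes: explosion de points p\'eriodiques paraboliques}. Thesis, Orsay, 1989.

\bibitem[Le]{Le} N. Levinson. Transformation of an analytic function of several variables to a canonical form. {\em Duke Math. J.} {\bf 28} (1961), 345--353.

\bibitem[Mi]{Mi} J. Milnor. {\em Dynamics in One Complex Variable}, third edition. Princeton University Press, 2006.

\bibitem[SW]{SW} W. Shen and Y. Wang. Primitive tuning via quasiconformal surgery. {\em Israel J. Math.} {\bf 245} (2021), 259--293.

\bibitem[YZ]{YZ} Y. Yin and Y. Zhai. No invariant line fields on Cantor Julia sets. {\em Forum Math.} {\bf 22} (2010), 75--94.

\bibitem[Zh]{Zh} Y. Zhai. Rigidity for rational maps with Cantor Julia sets. {\em Sci. China Ser. A} {\bf 51} (2008), 79--92.

\end{thebibliography}

\end{document}
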